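\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cL{\mathcal{L}}
\def\1{\mathbf{1}}
\let\e=\varepsilon
\let\vp=\varphi
\let\ol=\overline
\let\ul=\underline

\begin{document}
\title{\bf The position of Fisher-KPP fronts in arbitrary time-dependent media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Fisher-KPP equations in $\R^N$ whose growth rate is an arbitrary function of time lying between two positive constants. We locate the level sets of the solutions with compactly supported initial data up to a bounded error, uniformly in time and with respect to the medium. The formula involves only the one-dimensional heat equation in an explicit domain, and it extends the logarithmic law of Bramson and G\"artner to all such media. We also determine the order of the delay from an elementary geometric quantity. The results locate the critical transition front, as well as the maximum of branching Brownian motion with arbitrarily varying rates.
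\end{abstract}

\section{Introduction and main results}

The subject of this paper is the position of the interface between the states $1$ and $0$ for the solutions of
\begin{equation}\label{eq}
u_t=\Delta u+f(t,u),\qquad t>0,\ x\in\R^N.
\end{equation}
The reaction is of Fisher-KPP type and its dependence on time is arbitrary. It need not be periodic, ergodic, monotone, slowly varying or convergent, and the solutions may have no asymptotic speed. We shall nevertheless locate their level sets up to $O(1)$.

The function $f:[0,+\infty)\times[0,1]\to\R$ is locally Lipschitz continuous and $f(t,0)=f(t,1)=0$. We assume that
\begin{equation}\label{hyp}
\left\{\begin{array}{l}
\max\big(f_0(u),\,\mu(t)u-C_0u^{1+\omega}\big)\le f(t,u)\le\mu(t)\,u,\vspace{3pt}\\
0<\ul\mu\le\mu(t)\le\ol\mu
\end{array}\right.
\end{equation}
for all $t\ge0$ and $u\in[0,1]$. Here $C_0,\omega>0$, the function $\mu$ is locally Lipschitz continuous, and $f_0\in C^1([0,1])$ vanishes at $0$ and $1$, is positive in $(0,1)$ and satisfies $f_0'(0)>0$. The model case is $f(t,u)=\mu(t)u(1-u)$. The Lipschitz continuity only serves to make all solutions classical: no estimate will depend on the Lipschitz constants. We set
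$$M(t)=\int_0^t\mu(s)\,ds.$$

\subsection{Known results on front positions}

If $f$ does not depend on $t$ and $\mu\equiv1$, solutions with compactly supported data spread at the speed $2$, see~\cite{aw}. By the works of Bramson~\cite{b1,b2} and G\"artner~\cite{g}, their level sets lie at
\begin{equation}\label{bg}
|x|=2t-\frac{N+2}{2}\ln t+O(1).
\end{equation}
The logarithm comes from a linear problem with absorption at a moving boundary. A PDE proof based on this idea is given in~\cite{hnrr}.

For general time-dependent media, the theory has been developed in terms of the transition fronts of~\cite{bh}. Nadin and Rossi~\cite{nr} constructed fronts with a small constant decay rate $\kappa$, located at $\int_0^t(\kappa+\mu/\kappa)$. Nadin~\cite{n} constructed the critical front, which is a limit of solutions with step initial data. When $f$ has limits as $t\to\pm\infty$, Hamel and Rossi~\cite{hr} found the admissible pairs of past and future speeds. These pairs obey the rule that the decay rate of a front cannot increase. For the critical front and for localized initial data, these works give at best the position up to $o(t)$.

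Finer results are known for particular media, mostly in the language of branching Brownian motions and random walks. For coefficients depending on $t/T$, where $T$ is the observation time, the leading term is given by a concave hull~\cite{bk}. The correction is logarithmic for piecewise constant coefficients~\cite{fz1,o}, when the hull is touched only at the endpoints~\cite{bha}, and for several families of perturbations of constants~\cite{abgh}. It is of order $T^{1/3}$ for smooth coefficients which are strictly monotone in the appropriate direction~\cite{fz2,nrr}. In that case Maillard and Zeitouni~\cite{mz} reached the precision $O(1)$. Mallein~\cite{m} treated more general functions of $t/T$ with precision $o(T^{1/3})$. In i.i.d.\ random environments, Mallein and Mi{\l}o\'s~\cite{mm} found a logarithmic correction in probability, and Kriechbaum~\cite{k} proved tightness around a centering defined by a barrier probability. The papers~\cite{mz,k} are the closest to ours. Each of these results uses the structure of its medium. That the interface has bounded width is known much more generally~\cite{f,n}, but this does not tell where it is.

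\subsection{Location of the front up to a bounded error}

Fix $T\ge1$ and let $\widehat M$ be the least concave majorant of $M$ on $[0,T]$. For $s\in[0,T]$, define
\begin{equation}\label{defGamma}
\lambda(s)=\sqrt{\widehat M'(s)},\qquad\gamma(s)=2\int_0^s\lambda,\qquad\Gamma(s)=\int_0^s\Big(\lambda+\frac{\mu}{\lambda}\Big).
\end{equation}
The function $\lambda$ is Lipschitz continuous and nonincreasing, and it is constant on each component of $\{\widehat M>M\}$. Hence
\begin{equation}\label{gap}
\gamma-\Gamma=\frac{\widehat M-M}{\lambda}\ge0,\quad\hbox{with equality at $0$, at $T$, and wherever $\lambda'\ne0$.}
\end{equation}
An integration by parts shows that $\Gamma(T)$ is the minimum of $\int_0^T(\kappa+\mu/\kappa)$ over all positive nonincreasing functions $\kappa$. This is the first-order position suggested by~\cite{bk,hr,nr}.

We use $\Gamma$ as an absorbing barrier. Put $K=1+\ol\mu/\sqrt{\ul\mu}$, and let $w$ and $q$ be the bounded solutions of
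\begin{equation}\label{wq}
\left\{\begin{array}{ll}
w_s=w_{xx},\quad -q_s=q_{xx}, & 0<s<T,\ x>\Gamma(s),\vspace{3pt}\\
w=q=0, & 0<s<T,\ x=\Gamma(s),\vspace{3pt}\\
w(0,x)=K^2xe^{-Kx},\quad q(T,x)=1. &
\end{array}\right.
\end{equation}
Write $U(s,x)=\int_x^{+\infty}w(s,x')\,dx'$ and $S(s)=U(s,\Gamma(s))$, so that $S(0)=1$. All these functions depend on $T$.

\begin{definition}\label{defX}
For $s\in[0,T]$, let
$$F(s)=-\ln S(s)-M(s),\qquad\theta(s)=\frac{1}{S(T)}\int_{\Gamma(s)}^{+\infty}U(s,x)\,q(s,x)\,dx.$$
The {\em delay} and the {\em front position} at time $T$ are
$$D(T)=\int_0^T\theta(s)F'(s)\,ds,\qquad X(T)=\Gamma(T)-D(T)-(N-1)\int_0^T\frac{ds}{1+\gamma(s)}.$$
\end{definition}

\begin{theorem}\label{th1}
Assume~\eqref{hyp}. Let $u$ solve~\eqref{eq} with a measurable, compactly supported initial datum $0\le u_0\le1$ which is not zero almost everywhere. For every $\e\in(0,1)$ there is $C_\e$ such that, for all $T\ge1$,
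\begin{equation}\label{main}
u(T,x)\ge1-\e\ \hbox{ if }|x|\le X(T)-C_\e,\qquad u(T,x)\le\e\ \hbox{ if }|x|\ge X(T)+C_\e.
\end{equation}
If $N=1$ and $u_0=\1_{(-\infty,0]}$, the same holds with $x$ in place of $|x|$. The constant $C_\e$ depends only on $\e$, $N$, $\ul\mu$, $\ol\mu$, $C_0$, $\omega$, $f_0$ and $u_0$.
\end{theorem}

The formula has a simple reading. The quantity $F'$ is the excess of the absorption rate at the barrier over the growth rate $\mu$, and $\theta(s)$ converts a loss of mass at time $s$ into a loss of distance at time~$T$. No free boundary or fixed point has to be found, although the barrier may end at a distance of order $T^{1/3}$ from the true front. Since $C_\e$ does not depend on the function $\mu$, the theorem also applies to media which vary with $T$, such as those of~\cite{fz2,mz,nrr}. We do not study the behaviour of the bounded remainder.

\subsection{The size of the delay}

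The order of $D(T)$ can be found without solving any equation. Extend $\lambda$ by $K$ on $(-\infty,0)$ and by $0$ on $(T,+\infty)$, and set
\begin{equation}\label{defell}
\ell(s)=\sup\Big\{L>0;\ \lambda(s-L)-\lambda(s+L)\le\frac1{\sqrt L}\Big\},\qquad I(T)=\int_0^T\frac{ds}{\ell(s)}.
\end{equation}
Thus $\ell(s)$ is the time scale on which the bending of $\gamma$ becomes comparable with diffusion, and $I(T)$ counts how many such scales are needed to cover $[0,T]$.

\begin{theorem}\label{th2}
The following holds with a constant $C$ depending only on $\ul\mu$ and $\ol\mu$.

{\rm(i)} The function $\theta$ is nondecreasing and $|\theta-1/\lambda|\le C\ell^{-1/2}$ in $[0,T]$.

{\rm(ii)} Both $D(T)$ and $F(T)$ lie between $C^{-1}I(T)-C$ and $C\,I(T)+C$. Moreover,
$$2\ln T-C\le I(T)\le C\,T^{1/3}.$$

{\rm(iii)} If $L^{-1}\int_t^{t+L}\mu\to\mu_*$ as $L\to+\infty$ uniformly in $t\ge0$, then $D(T)\sim F(T)/\sqrt{\mu_*}$ as $T\to+\infty$.
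\end{theorem}

Part~(iii) covers almost periodic media, and media with a limit as in~\cite{hr}. The latter class already displays a wide range of delays. If $\mu(t)=(1+(1+t)^{-\delta})^2$ with $0<\delta<1/2$, then $\lambda=\sqrt\mu$ and $\ell(s)$ is comparable with $1+\min(s^{2(1+\delta)/3},T-s)$. Hence $D(T)$ is of order $T^{(1-2\delta)/3}$, and every exponent in $(0,1/3)$ occurs. At the threshold $\delta=1/2$ the delay is logarithmic, with a coefficient which depends on the amplitude of the perturbation.

\begin{corollary}\label{cor1}
Let $\mu(t)=(1+\nu(1+t)^{-1/2})^2$ with $\nu\ge0$, and let $k_\nu$ be the lowest Dirichlet eigenvalue of $-\partial_{\zeta\zeta}+\zeta^2/16+\nu\zeta/2+1/4$ on $(0,+\infty)$. Then
$$X(T)=2T+4\nu\sqrt T-\Big(k_\nu+\frac N2\Big)\ln T+O(1).$$
\end{corollary}

Since $k_0=1$, the case $\nu=0$ is~\eqref{bg}.

\subsection{The critical transition front}

Let $N=1$ and assume that $f$ is defined and satisfies the above hypotheses for all $t\in\R$. Take $t_n\to-\infty$, let $u_n$ be the solution equal to $\1_{(-\infty,0]}$ at time $t_n$, and define $x_n$ by $u_n(0,x_n)=1/2$. Along a subsequence, which we do not relabel, $u_n(t,x+x_n)$ converges locally uniformly to the critical front $0<u^*<1$ of~\cite{n}. Denote by $X(t_0,t)$ the position given by Definition~\ref{defX} for $\mu(t_0+\cdot)$ and $T=t-t_0$.

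\begin{corollary}\label{cor2}
The function $X^*(t)=\limsup_{n\to+\infty}\big(X(t_n,t)-X(t_n,0)\big)$ is finite, and $u^*(t,X^*(t)+x)$ tends to $1$ as $x\to-\infty$ and to $0$ as $x\to+\infty$, uniformly in $t\in\R$.
\end{corollary}

\begin{proof}
The constants in Theorem~\ref{th1} do not depend on the initial time. In particular $x_n-X(t_n,0)$ is bounded. For fixed $t$, pass to the limit in~\eqref{main} along a subsequence realizing the limsup. The latter is finite because $0<u^*<1$.
\end{proof}

\subsection{Time-dependent diffusivity and branching Brownian motion}

Let $\sigma$ be locally Lipschitz continuous and lie between two positive constants. In the time variable $\int_0^t\sigma$, the equation $u_t=\sigma(t)\Delta u+f(t,u)$ takes the form~\eqref{eq} with reaction $f/\sigma$. Theorem~\ref{th1} therefore applies to it. We call $X_\sigma(T)$ the resulting position at the original time $T$.

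Consider a branching Brownian motion on $\R$, started from one particle at $0$, in which particles alive at time $s\le T$ have variance $2\sigma(T-s)$ per unit time and split in two at rate $\mu(T-s)$. Let $\mathcal M_T$ be the rightmost position at time $T$. By McKean's formula~\cite{mk}, $\P(\mathcal M_T\ge x)=u(T,x)$, where $f=\mu(t)u(1-u)$ and $u_0=\1_{(-\infty,0]}$. We obtain the following result.

\begin{corollary}\label{cor3}
If $\int_0^T\sigma\ge1$, then $\P\big(|\mathcal M_T-X_\sigma(T)|\ge C_\e\big)\le\e$, where $C_\e$ depends only on $\e$ and on the upper and lower bounds of $\mu$ and $\sigma$.
\end{corollary}

\noindent{\bf Outline of the paper.} In Section~\ref{sec2} we study Brownian motion conditioned to stay above $\Gamma$. The key estimate is Proposition~\ref{key}: outside a set of times of bounded expected measure, its drift is close to $2\lambda$, and this holds in a quantitative integral sense however irregular $\mu$ is. Section~\ref{sec3} gives the upper bound on $u$. It is motivated by the known link between first-passage laws, optimal stopping and the KPP free boundary problem~\cite{ej,bbp}: the function $U/S$ solves that problem with growth rate $\mu+F'$. We compare it with $u$ by a coupling. Section~\ref{sec4} gives the lower bound and ends the proof of Theorem~\ref{th1}. There the conditioned path is slowed down by a random drift whose expected energy is bounded and whose expected total effect is $D(T)+O(1)$. Theorem~\ref{th2} and Corollary~\ref{cor1} are proved in Section~\ref{sec5}.

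\section{Brownian motion conditioned to stay above the barrier}\label{sec2}

From now on $T\ge1$ is fixed. The symbols $c$, $C$ and $O(1)$ refer to positive constants depending only on the data listed in Theorem~\ref{th1}. In statements about the linear problem~\eqref{wq} they depend only on $\ul\mu$ and $\ol\mu$. With $\ul\lambda=\sqrt{\ul\mu}$, one has
$$\ul\lambda\le\lambda\le K-1\quad\hbox{and}\quad 2\ul\lambda\le\Gamma'\le2K\quad\hbox{in }[0,T].$$
For $x>\Gamma(s)$ we use the notation
$$y=x-\Gamma(s),\qquad z=x-\gamma(s),\qquad\alpha=-\frac{w_x}{w},\qquad\beta=\frac{q_x}{q},\qquad R=\frac Uw,\qquad p=\frac{wq}{S(T)}.$$
By~\eqref{gap}, $z\le y$. We also write $z_\pm=\max(\pm z,0)$.

\subsection{Pointwise estimates}

\begin{lemma}\label{lempt}
{\rm(i)} The function $\alpha$ is nondecreasing in $x$, and $\beta$ is nonincreasing in $x$.

{\rm(ii)} Let $P$ be an affine function with slope $2k\in[0,2K]$, and let $x>P(s)$. Then
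$$\alpha(s,x)\ge k-\frac1{x-P(s)}\ \hbox{ if }\Gamma\le P\hbox{ in }[0,s],\qquad\beta(s,x)\le k+\frac1{x-P(s)}\ \hbox{ if }\Gamma\le P\hbox{ in }[s,T].$$

{\rm(iii)} One has
\begin{equation}\label{ab}
\ul\lambda-\frac1y\le\alpha\le K-\frac1y,\qquad0\le\beta\le K+\frac1y,
\end{equation}
\begin{equation}\label{prof}
\ul\lambda^2ye^{-Ky}\le\frac wS\le K^2ye^{-\ul\lambda y},\qquad\frac1K+\frac1{K^2y}\le R\le\frac1{\ul\lambda}+\frac1{\ul\lambda^2y},\qquad|F'|\le C.
\end{equation}
\end{lemma}

\begin{proof}
(i) If absorption acts only at finitely many times, the analogues of $w$ and $q$ are obtained from log-concave data by Gaussian convolutions and multiplications by indicators of half-lines. These operations preserve log-concavity~\cite{p}. Refining the set of times shows that $w(s,\cdot)$ and $q(s,\cdot)$ are log-concave. The same approximation shows that $q$ is nondecreasing in $x$.

(ii) The function $v(t,\zeta)=e^{k\zeta+k^2t}w(t,P(t)+\zeta)$ solves the heat equation, so $\tilde v=v-\zeta v_\zeta$ solves
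\begin{equation}\label{tv}
\tilde v_t=\tilde v_{\zeta\zeta}-\frac2\zeta\,\tilde v_\zeta
\end{equation}
for $0<t\le s$ and $\zeta>0$. It grows at most exponentially, and $\tilde v=v\ge0$ at $\zeta=0$. At $t=0$, the quotient $v/\zeta$ is a positive multiple of $(1+P(0)/\zeta)e^{-(K-k)\zeta}$. This is nonincreasing, so $\tilde v(0,\cdot)\ge0$. The maximum principle gives $\tilde v\ge0$, which is the first inequality. For the second one, raise $P$ slightly to avoid the corner $(T,\Gamma(T))$, and apply the same argument backward in time to $e^{-k\zeta-k^2t}q(t,P(t)+\zeta)$.

(iii) The lower bound on $\alpha$ and the upper bound on $\beta$ follow from~(ii), with the lines through $(s,\Gamma(s))$ of slopes $2\ul\lambda$ and $2K$. Let now $P$ be the second of these lines and $k=K$. Then $P\le\Gamma$ in $[0,s]$, and~\eqref{tv} holds for $\zeta>\Gamma(t)-P(t)$. On the lateral boundary, $\tilde v=-\zeta v_\zeta\le0$. At $t=0$, $\tilde v\le0$ because $P(0)\le0$. Hence $\tilde v\le0$, that is, $\alpha\le K-1/y$.

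We have shown that $\partial_x\ln(w/y)\in[-K,-\ul\lambda]$. Integration gives the bounds on $w/S$ and $R$. Finally, $-S'/S=w_x(s,\Gamma(s))/S\in[\ul\lambda^2,K^2]$.
\end{proof}

\begin{lemma}\label{lemell}
The function $\ell$ is $1$-Lipschitz, and
\begin{equation}\label{ell}
K^{-2}\le\ell(s)\le C+\min(s,T-s),\qquad\int_0^T\ell^{-7/4}\le C,\qquad2\ln T-C\le I(T)\le CT^{1/3}.
\end{equation}
The oscillation of $\lambda$ on $J_s=[s-\ell(s)/2,s+\ell(s)/2]$ is at most $\sqrt{2/\ell(s)}$, and $J_s\subset[0,T]$ unless $\ell(s)\le C$. There is a Lipschitz function $\hat\lambda\le K$ such that
\begin{equation}\label{hatl}
0\le\hat\lambda-\lambda\le\sqrt{2/\ell}\quad\hbox{and}\quad|\hat\lambda'|\le C\ell^{-3/2}\quad\hbox{a.e.\ in }[0,T].
\end{equation}
\end{lemma}

\begin{proof}
If $L$ is admissible in~\eqref{defell} for $s$, then any positive $L'\le L-|s-s'|$ is admissible for $s'$. This gives the Lipschitz bound and the bound on the oscillation. The extended function $\lambda$ decreases from $K$ to $0$, with jumps at least $1$ at $0$ and at least $\ul\lambda$ at $T$. This gives the pointwise bounds on $\ell$, hence the lower bound on $I(T)$ and the inclusion $J_s\subset[0,T]$ for large $\ell(s)$.

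Since $\int_\R(\lambda(s-L)-\lambda(s+L))\,ds=2KL$, the set $\{\ell<L\}$ has measure at most $2KL^{3/2}$. Summing over dyadic values of $L$ bounds $\int\ell^{-7/4}$. Summing over dyadic $L\le T^{2/3}$ gives $I(T)\le CT^{1/3}$.

Finally, let $\hat\lambda(s)$ be the average of $\lambda$ over $[s-\ell(s)/2,s]$. The endpoints of this interval are Lipschitz in $s$, so $|\hat\lambda'|$ is at most $C/\ell$ times the oscillation of $\lambda$ there.
\end{proof}

\subsection{The conditioned process and its mean position}

Let $B$ be the Brownian motion with generator $\partial_{xx}$ and initial density $w(0,\cdot)$, conditioned on the event that it stays above $\Gamma$ in $[0,T]$. This event has probability $S(T)$, and $B_s$ has density $p(s,\cdot)$. Inside expectations and stochastic differentials, functions of $(s,x)$ are evaluated at $(s,B_s)$. For instance,
$$\theta(s)=\E R.$$

By Doob's transform, $B$ is a diffusion with drift $2\beta$. We shall mostly run it backward, from $s=T$ down to $s=0$. {\em Unless otherwise stated, differentials, martingales and adaptedness refer to the time $\tau=T-s$, while processes remain indexed by $s$.} Primes and subscripts $s$ on deterministic functions still denote derivatives in $s$. The reversed process is the Doob transform by $w$ of the killed Brownian motion, so
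\begin{equation}\label{sde}
dB=-2\alpha\,d\tau+\sqrt2\,dW
\end{equation}
for a standard Brownian motion $W$. Its space-time generator is $\cL=-\partial_s+\partial_{xx}-2\alpha\,\partial_x$. If $v$ solves the heat equation, then $\cL(v/w)=0$. Therefore, setting $G=\ln w+M$, we have
\begin{equation}\label{gen}
\cL\alpha=\cL R=0,\qquad\cL G=\alpha^2-\mu,\qquad\cL(G+\lambda y)=(\alpha-\lambda)^2-\lambda'y.
\end{equation}

Since $p_x=(\beta-\alpha)p$, we may define
$$\kappa(s)=\E\alpha=\E\beta\in[0,K],\qquad m(s)=\E z.$$
The function $\kappa=-S(T)^{-1}\int w_xq\,dx$ is continuous. It is nonincreasing in $s$, because $K-\alpha$ is a nonnegative local martingale, hence a supermartingale. From~\eqref{sde}, \eqref{ab} and~\eqref{prof} we get
\begin{equation}\label{basic}
m'=2(\kappa-\lambda),\qquad\E[1/y]\le K,\qquad1/K\le\theta\le C.
\end{equation}

\begin{lemma}\label{lemm}
In $[0,T]$ one has $m\ge0$, $\ \E z_+^2\le C\ell$, $\ \E|z|\le C\sqrt\ell$ and $|\kappa-\lambda|\le C\ell^{-1/2}$. In particular, $\E y\le C$ at $s=0$ and at $s=T$.
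\end{lemma}

\begin{proof}
Extend $\gamma=2\int_0^s\lambda$ to a concave function on $\R$. Its supporting lines lie above $\Gamma$. Fix $s$, and write $\ell=\ell(s)$ and $\delta=\ell^{-1/2}$. By~\eqref{defell}, one of the numbers $\lambda(s-2\ell)-\lambda(s)$ and $\lambda(s)-\lambda(s+2\ell)$ exceeds $\delta/4$.

In the first case, let $k=\lambda(s)+\delta/4$. The supporting line $P$ with slope $2k$ touches $\gamma$ at some $t\in[s-2\ell,s]$, so $P(s)-\gamma(s)=2\int_t^s(k-\lambda)\le\sqrt\ell$. Apply Lemma~\ref{lempt}~(ii) with $P$ for $\alpha$, and with the supporting line of slope $2\lambda(s)$ for $\beta$. This yields
$$\frac{p_x}p=\beta-\alpha\le-\frac\delta4+\frac2{z-\sqrt\ell}\le-\frac\delta8\quad\hbox{for }z\ge17\sqrt\ell.$$
In the second case the same bound follows by taking $k=\lambda(s)-\delta/4$ and exchanging the roles of the two lines. Thus $\P(z\ge17\sqrt\ell+r)\le e^{-\delta r/8}$ for $r\ge0$, and $\E z_+^2\le C\ell$.

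Where $\widehat M=M$, we have $z=y>0$ and so $m>0$. On each component of $\{\widehat M>M\}$, $\lambda$ is constant and $m$ is concave by~\eqref{basic}. Hence $m\ge0$ everywhere, and $\E|z|\le2\E z_+\le C\sqrt\ell$.

For the last bound we may assume that $J_s\subset[0,T]$. As $\kappa$ is nonincreasing, $m'\ge m'(s)-C\delta$ on the left half of $J_s$, and $m'\le m'(s)+C\delta$ on the right half. Integrating over these halves and using $m\ge0$, we obtain $|m'(s)|\le C\delta+2m(s)/\ell\le C\delta$.
\end{proof}

\subsection{An integral estimate which is independent of $T$}

Let $\Lambda(r)=\min(|r|^{7/2},r^2)$. Notice that $\Lambda(r+r')\le C(\Lambda(r)+\Lambda(r'))$.

\begin{proposition}\label{key}
One has
\begin{equation}\label{key1}
\E\int_0^T\big(\Lambda(\alpha-\lambda)+\Lambda(\beta-\lambda)\big)\,ds\le C
\end{equation}
and, for every $\e>0$,
\begin{equation}\label{key2}
\E\int_0^T(1+y^{-2})\,e^{-\e y}\,ds\le C_\e.
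\end{equation}
\end{proposition}

\begin{proof}
Set $v=\kappa-\alpha$ and $v^*=\beta-\kappa$. Both are nonincreasing in $x$, are bounded below by $-K$ and have mean zero. Their sum is $p_x/p$.

{\em Step 1: quadratic variations.} Let $\chi(r)=\min(|r|^{-1/2},r^{-2})$, whose integral over $\R$ is $6$. Let $\chi_n=\min(\chi,n)$ and $\Psi(r)=-\int_0^r\int_t^{+\infty}\chi_n(t')\,dt'dt$. Then $\Psi''=\chi_n$ and $-6\le\Psi'\le0$. By~\eqref{gen} and It\^o's formula,
$$d\Psi(v)=\Psi'(v)\,d\kappa+\chi_n(v)\,v_x^2\,d\tau+d(\hbox{local martingale}).$$
Now $\Psi(v)\le\Psi(-K)\le6K$, $\ \E|\Psi(v)|\le6\E|v|\le12K$, and the total variation of $\kappa$ is at most $K$. Localizing, taking expectations and letting $n\to+\infty$, we get
\begin{equation}\label{qv}
\E\int_0^T\chi(v)\,v_x^2\,ds\le C.
\end{equation}
In forward time, $\beta=q_x/q$ is a local martingale on $[0,T)$. The same argument thus gives~\eqref{qv} for $v^*$.

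{\em Step 2: an inequality at fixed time.} Fix $s<T$ and let $\phi(r)=\Lambda(r)/r$. This function is increasing and Lipschitz, and $(\phi')^2\le C\Lambda\chi$. Near the barrier, $|v|+|v^*|\le C/y$, while $p$ vanishes quadratically. The expectations below are therefore finite, and integration by parts produces no boundary term:
$$\E\Lambda(v)+\E[\phi(v)\,v^*]=\int\phi(v)\,p_x\,dx=\E\big[\phi'(v)\,|v_x|\big].$$
The functions $\phi(v)$ and $v^*$ are both nonincreasing in $x$, so their covariance is nonnegative. As $\E v^*=0$, the second term on the left is nonnegative. By the Cauchy-Schwarz inequality,
$$\E\Lambda(v)\le C\,\big(\E\Lambda(v)\big)^{1/2}\big(\E[\chi(v)v_x^2]\big)^{1/2}.$$
Hence $\E\int_0^T\Lambda(v)\le C$ by~\eqref{qv}, and likewise for $v^*$. Since $\Lambda(\kappa-\lambda)\le C\ell^{-7/4}$ by Lemma~\ref{lemm}, estimate~\eqref{key1} follows from~\eqref{ell}.

{\em Step 3: time spent near the barrier.} Another integration by parts gives
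$$\e\,\E e^{-\e y}=\E\big[e^{-\e y}(\beta-\alpha)\big]\le\frac\e2\,\E e^{-\e y}+C_\e\,\E\Lambda(\beta-\alpha).$$
Moreover, for $y\le1/(2K)$, \eqref{ab} gives $\lambda-\alpha\ge1/(2y)\ge1$, so that $y^{-2}\le4\Lambda(\alpha-\lambda)$. Thus~\eqref{key2} follows from~\eqref{key1}.
\end{proof}

\section{The upper bound}\label{sec3}

In this section, $r(x)=|x|$ if $N\ge2$ and $r(x)=x$ if $N=1$.

\begin{proposition}\label{proup}
If $0\le u_0\le1$ and $u_0(x)=0$ for large $r(x)$, then $u(T,x)\le Ce^{-c(r(x)-X(T))}$ in $\R^N$.
\end{proposition}

\begin{proof}
{\em Step 1: preparation.} Set
$$\ol\gamma=1+\gamma,\qquad k(s)=\exp\Big((N-1)\int_s^T\ol\gamma^{-2}\Big),\qquad K'=Ke^{(N-1)/(2\ul\lambda)}.$$
Then $1\le k(s)\le1+C/(1+s)$ and $kK\le K'$. By comparison we may replace $u_0$ by a larger smooth function with values in $(0,1]$ such that
\begin{equation}\label{data}
|\nabla u_0|\le Cu_0\quad\hbox{and}\quad\ln u_0(x)\le C-K'\max(r(x),0).
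\end{equation}
If $C_T$ is a Lipschitz constant of $f$ on $[0,T]\times[0,1]$, then $|\nabla u|\le e^{C_Tt}e^{t\Delta}|\nabla u_0|$, while $u\ge e^{t\Delta}u_0$. So $\mathbf b=-\nabla u/u$ is bounded in $[0,T]\times\R^N$. The size of this bound will play no role.

{\em Step 2: a coupling.} Fix $x\ne0$, which suffices by continuity. Let $Y$ solve
$$dY=-2\mathbf b(s,Y)\,d\tau+\sqrt2\,d\mathbf W,\qquad Y_T=x,$$
where $\mathbf W$ is a Brownian motion in $\R^N$. If $N\ge2$, $Y$ avoids the origin by Girsanov's theorem. Define a real Brownian motion by $dW^*=\nabla r(Y)\cdot d\mathbf W$. Let $a=w/U=1/R$, so that $0<a\le\min(K,K^2y)$, and let $B^*$ solve
$$dB^*=-2a(s,B^*)\,d\tau+\sqrt2\,dW^*.$$
We stop both processes at the value $s^*$ of $s$ at which $B^*$ first meets the barrier, with $s^*=0$ if this never happens. The starting point $B^*_T$ is independent of the Brownian motion and has density $U(T,\cdot)/S(T)$ on $(\Gamma(T),+\infty)$. This defines a finite measure $\P^*$ of total mass $\theta(T)$, whose integral is denoted by $\E^*$.

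Since $-a=U_x/U$, the process $B^*$ is the Doob transform by $U$ of the killed Brownian motion. On the event $\Omega_s=\{B^*>\Gamma\hbox{ in }[s,T]\}$, the variable $B^*_s$ therefore has density $Uq/S(T)=Rp$. Consequently,
\begin{equation}\label{star}
\P^*(s^*<s)=\theta(s)\ \hbox{ for }0<s\le T,\qquad\E^*\big[a\,\psi(B_s^*);\,\Omega_s\big]=\E\,\psi(B_s)\ \hbox{ for }0\le s\le T,
\end{equation}
for any $\psi$ of polynomial growth. In particular, $\theta$ is nondecreasing.

{\em Step 3: a differential inequality.} Consider
$$\mathcal J_s=\ln u(s,Y_s)-M(s)-\ln U(s,B_s^*)+k(s)\,a(s,B_s^*)\,\big(r(Y_s)-B_s^*\big).$$
The drift of $\ln u-M$ is $|\mathbf b|^2+\mu-f/u\ge b_r^2$, where $b_r=\mathbf b\cdot\nabla r$. The drift of $\ln U$ is $a^2$. The process $a=w/U$ is a bounded martingale. By the choice of $W^*$, the difference $r-B^*$ has no martingale part, and its drift is $2a-2b_r+(N-1)/r$. (Terms with a factor $N-1$ are omitted if $N=1$.) Hence the drift of $\mathcal J$ is at least
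$$b_r^2-a^2+2ka(a-b_r)+(N-1)\,ka\,\Big(\frac1r+\frac{r-B^*}{\ol\gamma^2}\Big)\ \ge\ -(k-1)^2a^2+(N-1)\,ka\,\Big(\frac1{\ol\gamma}-\frac{B^*-\gamma}{\ol\gamma^2}\Big).$$
Here we completed the square in $b_r$ and used $1/r+r/\ol\gamma^2\ge2/\ol\gamma$. The local martingales involved are martingales, because $a$ and $\mathbf b$ are bounded and $\sup|r(Y)-B^*|$ is square integrable. By~\eqref{star} and the bound $m(s)\le C\sqrt{1+s}$,
\begin{equation}\label{J1}
\E^*\mathcal J_{s^*}-\E^*\mathcal J_T\ge\int_0^T\Big[(N-1)\,k\Big(\frac1{\ol\gamma}-\frac m{\ol\gamma^2}\Big)-K(k-1)^2\Big]ds\ge(N-1)\int_0^T\frac{ds}{\ol\gamma}-C.
\end{equation}

{\em Step 4: the boundary terms.} At $s=T$, we use $U\le S$, \eqref{star} and $\E B_T\le\Gamma(T)+C$ to get
\begin{equation}\label{J2}
\E^*\mathcal J_T\ge\theta(T)\big(\ln u(T,x)+F(T)\big)+r(x)-\Gamma(T)-C.
\end{equation}
If $s^*>0$, then $a=0$ and $U=S$ at time $s^*$. Since $u\le1$, this gives $\mathcal J_{s^*}\le F(s^*)$. If $s^*=0$, then~\eqref{data}, $ka\le K'$ and $U(0,x')\ge e^{-Kx'}$ give $\mathcal J_0\le C+KB_0^*$. Moreover $\E^*[B_0^*;\Omega_0]$ is the value of $\E[Ry]$ at $s=0$, which is at most $C$. As $F(0)=0$, we obtain
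\begin{equation}\label{J3}
\E^*\mathcal J_{s^*}\le\int_0^TF\,d\theta+C=\theta(T)F(T)-D(T)+C.
\end{equation}
Combining~\eqref{J1}--\eqref{J3} yields $\theta(T)\ln u(T,x)\le X(T)-r(x)+C$. The conclusion follows, since $0<\theta(T)\le C$ and $u\le1$.
\end{proof}

\section{The lower bound: end of the proof of Theorem~\ref{th1}}\label{sec4}

We return to the process~\eqref{sde}. Near the barrier, $G=\ln w+M$ is close to $-F$, which may be too irregular to be compensated by a deterministic drift of bounded energy. We compensate for it by an adapted drift, which needs to follow $F$ only when the path is near the barrier.

\subsection{Construction of a drift with bounded energy}\label{sec41}

\subsubsection*{Step 1: a slowly varying majorant of $G$}

Let $h(s,z)=z$ for $z\ge0$ and $h(s,z)=\sqrt{\ell(s)}\tanh\big(z/\sqrt{\ell(s)}\big)$ for $z\le0$. This function is $C^2$ in $z$, and
$$|h|\le\sqrt\ell+z_+,\qquad0\le h_z\le1,\qquad|h_s|+|h_{zz}|\le C\ell^{-1/2}.$$
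Define $Z=G+\lambda y+(\hat\lambda-\lambda)\,h(s,z)$. By~\eqref{hatl} and $z\le y$,
\begin{equation}\label{ZG}
\ul\lambda y-2\le Z-G\le Ky.
\end{equation}
It\^o's formula applies to $Z$, since $\lambda$, $\hat\lambda$ and $\ell$ are Lipschitz. Where $\lambda'\ne0$ we have $h=z=y$, so the terms containing $\lambda'$ cancel, and~\eqref{gen} gives
$$\cL Z=(\lambda-\alpha)^2-\hat\lambda'h+(\hat\lambda-\lambda)\big(h_{zz}-h_s+2(\lambda-\alpha)h_z\big),\qquad Z_x=\lambda-\alpha+(\hat\lambda-\lambda)h_z.$$
Put $b=|\alpha-\lambda|+\ell^{-1/2}$ and $Q=\Lambda(b)+\ell^{-3}z_+^2$. By Lemmas~\ref{lemell} and~\ref{lemm} and Proposition~\ref{key},
\begin{equation}\label{Zest}
|Z_x|\le Cb,\qquad|\cL Z|\le C\big(b^2+\ell^{-3/2}z_+\big),\qquad\E\int_0^TQ\,ds\le C.
\end{equation}

\subsubsection*{Step 2: following $Z$ with an absolutely continuous process}

Let $\vp=\tanh^7$. Define the adapted processes $V$ and $\xi$ by the ordinary differential equation
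$$dV=\vp(\xi)\,d\tau,\qquad\xi=Z-V,\qquad\xi_T=0.$$

\begin{lemma}\label{lemtrack}
One has $\displaystyle\E\int_0^T\vp(\xi)^2ds\le C$ and $\displaystyle\E\sup_{[0,T]}|\xi|\le C$.
\end{lemma}

\begin{proof}
Let $\Psi(r)=\int_0^r\vp$, so that $\Psi\ge0$ and $\Psi(r)\ge|r|-C$. Then
$$d\Psi(\xi)=\big(-\vp^2+\vp\,\cL Z+\vp'Z_x^2\big)\,d\tau+\sqrt2\,\vp Z_x\,dW.$$
We have $|\vp|+\vp'\le8|\vp|^{6/7}$. Furthermore, for every $\e>0$,
$$|\vp|^{6/7}b^2\le\e\vp^2+C_\e\Lambda(b).$$
This is obvious if $b\ge1$, and it is Young's inequality with exponents $7/3$ and $7/4$ if $b\le1$. By~\eqref{Zest}, the drift of $\Psi(\xi)$ is thus at most $-\vp^2/2+CQ$. Localizing and taking expectations gives the first bound. The quadratic variation of the martingale part is at most $C\int(\vp^2+Q)$, whose expectation is now known to be bounded. Doob's inequality gives $\E\sup\Psi(\xi)\le C$.
\end{proof}

\subsubsection*{Step 3: the drift and its mean}

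Let $R_1=1/\ul\lambda+1/\ul\lambda^2$. Fix a smooth, concave, nondecreasing function $g$ with $g(r)=r$ for $r\le R_1$ and $g$ constant on $[R_1+2,+\infty)$. Set $\hat R=g(R)$. By~\eqref{prof}, $\hat R=R$ for $y\ge1$. By~\eqref{gen},
$$d\hat R=-dA+\sqrt2\,\hat R_x\,dW,\qquad dA=-g''(R)R_x^2\,d\tau\ge0.$$
The measure $dA$ is carried by the times at which $R_1\le R\le R_1+2$, and at those times $c\le y\le1$. Since $\hat R$ is positive and bounded, the conditional expectation of the future increase of $A$ is always at most $C$. We draw two consequences:
\begin{equation}\label{Rest}
\E\int_0^T\hat R_x^2\,ds\le C,\qquad\E\int(1+|\xi|)\,dA\le C.
\end{equation}
The first one follows from It\^o's formula for $\hat R^2$. For the second one, bound $|\xi|$ by its running maximum $\xi^*$, which is adapted, continuous and increasing. Then $\int\xi^*dA$ is the integral of the future increase of $A$ against $d\xi^*$. Its expectation is thus at most $C\,\E\sup|\xi|$.

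Our drift is the bounded adapted process
$$\eta=\vp(\xi)\,\hat R.$$

\begin{lemma}\label{lemmean}
One has $\displaystyle\E\int_0^T\eta^2\,ds\le C$ and $\displaystyle\E\int_0^T\eta\,ds=D(T)+O(1)$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lemtrack}. For the second one, let $n=V+F$. Then $n=\ln(w/S)+(Z-G)-\xi$, so~\eqref{prof} and~\eqref{ZG} give
$$|n|\le C(1+y+|\ln y|)+|\xi|.$$
It\^o's formula reads
$$d(n\hat R)=(\eta-F'\hat R)\,d\tau-n\,dA+\sqrt2\,n\hat R_x\,dW.$$
The last term is a martingale, by~\eqref{Rest} and because $\sup|n|\le|n_T|+CT$ is square integrable. We have $\E|n|\le C$ at $s=0$ and $s=T$, by~\eqref{basic} and Lemmas~\ref{lemm} and~\ref{lemtrack}. We also have $\E\int|n|\,dA\le C$ by~\eqref{Rest}. Hence
$$\E\int_0^T\eta\,ds=\int_0^TF'\,\E\hat R\,ds+O(1).$$
Finally, $|R-\hat R|\le Cy^{-1}\1_{\{y\le1\}}$ and $|F'|\le C$. By~\eqref{key2}, replacing $\E\hat R$ with $\E R=\theta$ changes the right-hand side by $O(1)$.
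\end{proof}

\subsubsection*{Step 4: the likelihood of the modified path}

Set
$$\tilde\alpha=\alpha-\frac\eta2,\qquad\tilde B_s=B_s-B_T+\int_s^T\eta,\qquad\hbox{so that}\qquad d\tilde B=-2\tilde\alpha\,d\tau+\sqrt2\,dW.$$
Define $H$ by $H_T=0$ and $dH=(\tilde\alpha^2-\mu)\,d\tau-\sqrt2\,\tilde\alpha\,dW$. Thus $e^H$ is the Girsanov density of $\tilde B$ divided by the growth factor $e^{M(T)-M(s)}$.

\begin{lemma}\label{lemH}
There is a random variable $\Xi\ge0$ such that
$$\E\,\Xi\le C,\qquad\sup_{[0,T]}H\le\Xi,\qquad\int_0^Te^{\omega H}ds\le e^{\omega\Xi}.$$
\end{lemma}

\begin{proof}
By~\eqref{gen},
$$d(H-G+V)=\Big(\vp(\xi)(1-\alpha\hat R)+\frac{\eta^2}4\Big)d\tau+\frac\eta{\sqrt2}\,dW,$$
and at $s=T$ this process equals $Z-G\le Ky$. The identity $R_x=\alpha R-1$ and~\eqref{ab} give
$$|1-\alpha\hat R|\le|\hat R_x|+Cy^{-1}\1_{\{y\le1\}}.$$
It follows from Lemma~\ref{lemtrack}, \eqref{Rest}, \eqref{key2} and Doob's inequality that $\E\sup(H-G+V)_+\le C$. Now $H=(H-G+V)+\xi-(Z-G)$. By~\eqref{ZG}, we have $H\le\Xi_0-\ul\lambda y$ in $[0,T]$, for some $\Xi_0\ge0$ with $\E\,\Xi_0\le C$. In view of~\eqref{key2}, we may take
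$$\Xi=\Xi_0+\frac1\omega\ln\Big(1+\int_0^Te^{-\omega\ul\lambda y}ds\Big).\qedhere$$
\end{proof}

\subsection{From the modified path to the nonlinear equation}

The next lemma is an analogue, for a general reaction term, of the spine argument for branching processes~\cite{lpp}.

\begin{lemma}\label{lemspine}
Let $\mathbf W$ be a Brownian motion in $\R^N$ and $\mathbf e$ an adapted unit vector such that $\mathbf e\cdot d\mathbf W=dW$. Let $Y$ solve
\begin{equation}\label{Y}
dY=-2\tilde\alpha\,\mathbf e\,d\tau+\sqrt2\,d\mathbf W,\qquad Y_T=x,
\end{equation}
up to some stopping time. Then, for any solution $0<u\le1$ of~\eqref{eq}, any $\delta\in(0,1]$ and any $j\ge0$,
$$\P\big(\Xi\le j\hbox{ and }u(s,Y_s)\ge\delta\hbox{ for some }s>0\big)\le\delta^{-1}e^{C_0+j}\,u(T,x).$$
\end{lemma}

\begin{proof}
Let $v_s=u(s,Y_s)e^{-H_s}$. By It\^o's formula, the drift of $v$ is $(\mu-f/u)\,v$. Hence
$$\tilde v_s=v_s\exp\Big(-\int_s^T(\mu-f/u)\Big)$$
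is a nonnegative local martingale starting from $u(T,x)$. On the event in the statement, $v$ reaches $[\delta e^{-j},+\infty)$. Before the first such time, \eqref{hyp} gives $\mu-f/u\le C_0v^\omega e^{\omega H}\le C_0e^{-\omega j}e^{\omega H}$, and the integral of this is at most $C_0$ by Lemma~\ref{lemH}. Thus $\sup\tilde v\ge\delta e^{-j-C_0}$ on this event. The maximal inequality for nonnegative supermartingales ends the proof.
\end{proof}

Let $X_1=\Gamma(T)-D(T)$, and let $\Pi=-\tilde B_0=B_T-B_0-\int_0^T\eta$ be the distance covered by the modified path. We claim that
\begin{equation}\label{tight}
\E|\Pi-X_1|\le C.
\end{equation}
By Lemmas~\ref{lemm} and~\ref{lemmean}, $\E\Pi=X_1+O(1)$. Apply Lemma~\ref{lemspine} in dimension one to the solution with datum $\1_{(-\infty,0]}$, with $Y=x+\tilde B$, $x=X_1+r$ and $\delta=1/2$. If $\Pi>x$, then $Y_0<0$ and $u(s,Y_s)\to1$ as $s\to0$. Proposition~\ref{proup} therefore gives
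$$\P(\Pi>X_1+r)\le\P(\Xi>j)+Ce^{j-cr}\quad\hbox{for all }r,j\ge0.$$
Taking $j=cr/2$ and integrating in $r$, we get $\E(\Pi-X_1)_+\le C$. Together with the value of $\E\Pi$, this proves~\eqref{tight}.

\begin{proposition}\label{prolow}
Let $u$ be as in Theorem~\ref{th1}. There are $c_1,C_2>0$ such that $u(T,x)\ge c_1$ whenever $|x|\le X(T)-C_2$.
\end{proposition}

\begin{proof}
The nonnegative random variables
$$\Xi,\qquad|\Pi-X_1|,\qquad B_1,\qquad\int_0^T\eta^2ds,\qquad\int_1^T\frac{z_-}{s^2}\,ds$$
have bounded expectations. For the last one, this is because $\E|z|\le C\sqrt{1+s}$. Hence there are a constant $C_1$ and an event $\Omega$ of probability at least $1/2$ on which they are all at most $C_1$.

Let $\rho$ be a large constant, to be chosen below. By~\cite{aw}, the solution of $v_t=\Delta v+f_0(v)$ with datum $u_0$ is positive and converges locally uniformly to $1$. By comparison, there is $\delta>0$ such that $u(s,x')\ge\delta$ for $s\ge1$ and $|x'|\le\rho$. We may thus assume that $|x|>\rho$.

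Let $\mathbf W'$ be an independent Brownian motion in $\R^N$. We solve~\eqref{Y} with
$$\mathbf e=Y/|Y|,\qquad d\mathbf W=\mathbf e\,dW+(\mathrm{Id}-\mathbf e\otimes\mathbf e)\,d\mathbf W',$$
until $|Y|=\rho$ or $s=1$. The process $r=|Y|$ satisfies $dr=d\tilde B+(N-1)\,d\tau/r$. Suppose that $\Omega$ occurs and that $r>\rho$ in $[1,T]$. Then, for $s\in[1,T]$,
\begin{equation}\label{rad}
r_s=r_1+\tilde B_s-\tilde B_1-\int_1^s\frac{N-1}r\ \ge\ \rho+B_s-C_1-\sqrt{C_1s}-\int_1^s\frac{N-1}r.
\end{equation}
We have $B_s\ge\Gamma(s)\ge2\ul\lambda s$, and the integral is at most $(N-1)s/\rho$. We fix $\rho$ so large that~\eqref{rad} forces $r_s\ge\ul\lambda s$. Inserting this bound in~\eqref{rad} gives $\gamma(s)-r_s\le z_-+C\sqrt s$, whence
$$\int_1^T\Big(\frac1r-\frac1{1+\gamma}\Big)ds\le C\int_1^T\frac{z_-+\sqrt s}{s^2}\,ds\le C.$$
Moreover, $\tilde B_T-\tilde B_1=\Pi+B_0-B_1+\int_0^1\eta\ge X_1-C$. The equality in~\eqref{rad} at $s=T$ now shows that $|x|>X(T)-C_2$ for some constant $C_2$.

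Consequently, if $|x|\le X(T)-C_2$, then on $\Omega$ the process $Y$ reaches the sphere of radius $\rho$ at some $s\ge1$. Lemma~\ref{lemspine} with $j=C_1$ gives $u(T,x)\ge\delta e^{-C_0-C_1}/2$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{th1}}

The second inequality in~\eqref{main} follows from Proposition~\ref{proup}, applied also to $u(t,-x)$ when $N=1$ and $u_0$ has compact support.

We prove the first one, starting with compactly supported data. By~\cite{aw}, there is $L>0$ such that the solution of $v_t=\Delta v+f_0(v)$ with datum $c_1\1_{\{|x|\le1\}}$ satisfies $v(L,0)\ge1-\e$. Since $X(T)\le CT$, the assertion is void for large $C_\e$ unless $T\ge L+1$ and $X(T)\ge C_2$. In that case, Proposition~\ref{prolow} at time $T-L$ and the comparison principle give
$$u(T,x)\ge1-\e\quad\hbox{for }|x|\le X(T-L)-C_2-1.$$
On the other hand, Proposition~\ref{proup} at time $T-L$ and comparison with an exponential supersolution give
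$$u(T,x)\le Ce^{(c^2+\ol\mu)L}e^{-c(x_1-X(T-L))}.$$
At $x=(X(T)-C_2,0,\dots,0)$ the left-hand side is at least $c_1$. Hence $X(T)\le X(T-L)+C(1+L)$, and the first inequality in~\eqref{main} follows.

For the step datum, $u$ is nonincreasing in $x$ and $u\ge e^{t\Delta}u_0\ge1/2$ for $x\le0$. Therefore $u(T,x)\ge\min(c_1,1/2)$ for all $x\le X(T)-C_2$, and the above argument applies to all $T\ge L+1$. For $T\le L+1$ it suffices to use $u\ge e^{t\Delta}u_0$. The proof of Theorem~\ref{th1} is complete.\hfill$\Box$

\section{The size of the delay: proofs of Theorem~\ref{th2} and Corollary~\ref{cor1}}\label{sec5}

\subsection{Proof of Theorem~\ref{th2}}

Since $\lambda R-1=(\lambda-\alpha)R+R_x$, we have
\begin{equation}\label{Rl}
|\hat R-1/\lambda|\le C\big(|\alpha-\lambda|+|\hat R_x|+\1_{\{y\le1\}}\big).
\end{equation}

\subsubsection*{Step 1: proof of part (i)}

The monotonicity of $\theta$ was shown in~\eqref{star}. For $s<T$, integration by parts gives $\E[\beta R]=S(T)^{-1}\int Uq_x\,dx=1$. Hence
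$$1-\lambda\theta=\frac{\kappa-\lambda}\lambda+\E\big[(\beta-\lambda)(R-1/\lambda)\big].$$
By~\eqref{Rl}, \eqref{ab} and~\eqref{prof}, the absolute value of the expression in brackets is at most
$$C\big((\alpha-\lambda)^2+(\beta-\lambda)^2+\hat R_x^2+y^{-2}\1_{\{y\le1\}}\big).$$
Fix $s$ and write $\ell=\ell(s)$. As $\theta$ is bounded, we may assume that $J_s\subset[0,T]$. For every $r\in\R$ one has $r^2\le\ell^{-1/2}+C\ell^{3/8}\Lambda(r)$. Proposition~\ref{key}, Lemma~\ref{lemm} and~\eqref{Rest} therefore give $\int_{J_s}|\theta-1/\lambda|\le C\sqrt\ell$. By monotonicity, $\theta(s)$ lies between the averages of $\theta$ over the two halves of $J_s$. Since the oscillation of $\lambda$ on $J_s$ is at most $\sqrt{2/\ell}$, part~(i) follows.

\subsubsection*{Step 2: comparison of $D(T)$ with $F(T)$}

Introduce the nondecreasing function
$$\Phi(s)=\int_0^s\big(\E(\alpha-\lambda)^2+|\lambda'|\,m\big).$$
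By~\eqref{gen}, $\E[G+\lambda y]+\Phi$ is constant in $[0,T]$, the martingale part being square integrable by~\eqref{key1}. By~\eqref{prof}, \eqref{basic} and Lemma~\ref{lemm}, $\E[G+\lambda y]=-F+O(1)$ at $s=0$ and at $s=T$. Hence
\begin{equation}\label{PhiF}
\Phi(T)=F(T)+O(1).
\end{equation}
Moreover, $\E V=-\Phi+O(1)$ in $[0,T]$, because $\E|\xi|\le C$ and $(\hat\lambda-\lambda)\,\E|h|\le C$. Since $(\E V)'=-\E\vp(\xi)$ and $1/\lambda$ is monotone and bounded, integration by parts gives
$$\int_0^T\frac{\E\vp(\xi)}\lambda\,ds=\int_0^T\frac{\Phi'}\lambda\,ds+O(1).$$
By~\eqref{Rl}, Lemma~\ref{lemtrack} and the Cauchy-Schwarz inequality, $\E\int_0^T|\vp(\xi)|\,|\hat R-1/\lambda|\le C(1+\sqrt{\Phi(T)})$. Lemma~\ref{lemmean} then yields
\begin{equation}\label{DPhi}
D(T)=\int_0^T\frac{\Phi'}\lambda\,ds+O\big(1+\sqrt{\Phi(T)}\big).
\end{equation}
In view of~\eqref{PhiF}, \eqref{DPhi} and~\eqref{ell}, it is enough to prove the bounds of part~(ii) for $F(T)$.

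\subsubsection*{Step 3: lower bound on $F(T)$}

In forward time, the drift of $\ln q-M-\lambda y$ is $(\beta-\lambda)^2-\lambda'y\ge(\beta-\lambda)^2$. We have $q\le1$. At $s=0$, $\E[1/q]=1/S(T)$, so $\E\ln q\ge\ln S(T)$ by Jensen's inequality. It follows that $\E\int_0^T(\beta-\lambda)^2\le F(T)+C$. With~\eqref{PhiF}, we get
$$\E\int_0^T(\beta-\alpha)^2ds\le4F(T)+C.$$
On the other hand, $\E|\beta-\alpha|=\int|p_x|\,dx\ge\max p(s,\cdot)\ge c\,\ell^{-1/2}$, the last inequality because $\E|z|\le C\sqrt\ell$. Thus $c\,I(T)\le F(T)+C$.

\subsubsection*{Step 4: upper bound on $F(T)$}

We again use forward time. Let $\Theta$ be the stationary diffusion in $(0,\pi)$ with generator $\partial_{\zeta\zeta}+2\cot\zeta\,\partial_\zeta$ and invariant density $(2/\pi)\sin^2\zeta$. The process
$$\gamma(s)+\sqrt{\ell(s)}\ \Theta\Big(\int_0^s\frac{dt}{\ell(t)}\Big)$$
stays above $\Gamma$, and its initial density is at most $Cw(0,\cdot)$. It has the same diffusion coefficient as $B$, and its drift is $2\lambda+j$, where $j=\ell^{-1/2}(2\cot\Theta+\ell'\Theta/2)$. Notice that $\E j=\frac\pi2(\sqrt\ell)'$ and $\E j^2\le C/\ell$.

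A probability measure carried by an event of probability $S(T)$ has relative entropy at least $-\ln S(T)$. Estimating this entropy by Girsanov's theorem, we find
$$-\ln S(T)\le C+\frac14\,\E\int_0^T(2\lambda+j)^2ds\le C+M(T)+\frac\pi2\int_0^T\lambda\,(\sqrt\ell)'\,ds+C\,I(T).$$
By~\eqref{hatl},
$$\int_0^T\lambda\,(\sqrt\ell)'=\int_0^T(\lambda-\hat\lambda)(\sqrt\ell)'-\int_0^T\hat\lambda'\sqrt\ell+O(1)\le C\,I(T)+C.$$
Hence $F(T)\le C\,I(T)+C$, and part~(ii) is proved.

\subsubsection*{Step 5: proof of part (iii)}

For $\e>0$ there is $A_\e$ such that $|M(t')-M(t)-\mu_*(t'-t)|\le\e|t'-t|+A_\e$ for all $t,t'\ge0$. Affine upper bounds for $M$ also hold for $\widehat M$. By concavity,
$$\mu_*-\e-\frac{A_\e}{T-s}\le\frac{M(T)-\widehat M(s)}{T-s}\le\lambda(s)^2\le\frac{\widehat M(s)}s\le\mu_*+\e+\frac{A_\e}s.$$
Thus $|\lambda^2-\mu_*|\le2\e$ in $[L,T-L]$, where $L=A_\e/\e$. By~\eqref{key1} and Lemma~\ref{lemm}, the increments of $\Phi$ on $[0,L]$ and $[T-L,T]$ are bounded independently of $T$. Since $\Phi(T)\to+\infty$ by part~(ii), the conclusion follows from~\eqref{PhiF} and~\eqref{DPhi}.\hfill$\Box$

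\subsection{Proof of Corollary~\ref{cor1}}

Here $M$ is concave, so $\lambda=\sqrt\mu$ and $\Gamma(s)=\gamma(s)=2s+4\nu(\sqrt{1+s}-1)$. The function $v(s,y)=e^{M(s)+\lambda(s)y}\,w(s,\Gamma(s)+y)$ solves
\begin{equation}\label{ss}
v_s=v_{yy}-\frac{\nu y}{2(1+s)^{3/2}}\,v\ \hbox{ for }y>0,\qquad v(s,0)=0,
\end{equation}
and $v(s,1)$ is comparable with $e^{-F(s)}$ by~\eqref{prof}. Let $\chi>0$ be an eigenfunction associated with $k_\nu$. It is a parabolic cylinder function, with $\chi'(0)>0$ and $\chi(\zeta)=\zeta^{O(1)}e^{-\zeta^2/8-\nu\zeta}$ as $\zeta\to+\infty$. With $\zeta=y/\sqrt{1+s}$, a direct computation shows that
$$\ul v=(1+s)^{-k_\nu}e^{-\zeta^2/8}\chi(\zeta)\quad\hbox{and}\quad v^*=(1+s)^{k_\nu-1/2}e^{\zeta^2/8}\chi(\zeta)$$
solve~\eqref{ss} and its adjoint, respectively. By comparison $v\ge c\,\ul v$, so $v(s,1)\ge c(1+s)^{-k_\nu-1/2}$. Conversely, $\int vv^*dy$ is constant. Bounding $v$ on $[s/2,s]$ by means of the Dirichlet heat kernel, we get, for $s\ge1$,
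$$v(s,1)\le Cs^{-3/2}\int_0^{+\infty}ye^{-y^2/(4s)}\,v(s/2,y)\,dy\le Cs^{-k_\nu-1/2}\int_0^{+\infty}(vv^*)(s/2,y)\,dy.$$
Therefore $F(s)=(k_\nu+1/2)\ln(1+s)+O(1)$. Since $\theta$ is monotone and bounded, integration by parts gives
$$D(T)=\Big(k_\nu+\frac12\Big)\int_0^T\frac{\theta(s)}{1+s}\,ds+O(1).$$
In this example $\ell(s)\ge c(1+\min(s,T-s))$, so $|\theta(s)-1|\le C(1+\min(s,T-s))^{-1/2}$ by Theorem~\ref{th2}~(i). Hence $D(T)=(k_\nu+1/2)\ln T+O(1)$. Finally, $\int_0^Tds/(1+\gamma)=\frac12\ln T+O(1)$, and the formula for $X(T)$ follows.\hfill$\Box$

\end{document}
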